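\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{A gluing construction of compact $G_2$ spaces with isolated conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}
\maketitle

\begin{abstract}
We construct compact spaces with holonomy $G_2$ and isolated conical singularities, by gluing in a limit where they collapse along circles to the quotient of a nodal Calabi-Yau 3-fold by an antiholomorphic involution.
\end{abstract}

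\section{Introduction and background}

Let $Y$ be a projective Calabi-Yau 3-fold whose singularities are nodes, and let $\iota$ be an antiholomorphic involution acting freely on the smooth locus $Y^\circ$. Suppose that $\iota$ lifts to an involution of a principal circle bundle $P\to Y^\circ$, reversing the circle action. Our goal is to compactify the 7-manifold $P/\iota$ and to equip it with a collapsing family of holonomy $G_2$ metrics, whose circle fibres have length close to $2\pi\epsilon$ for $0<\epsilon\ll1$. Nodes of $Y$ will become conical singularities of these metrics.

By a \emph{compact $G_2$ conifold} we mean a compact space $M$ with a nonempty finite set of singular points, and a torsion-free $G_2$-structure $\phi$ on their complement $M^\circ$, with the following local form. A neighbourhood of each singular point is identified with a neighbourhood of the vertex of a non-flat $G_2$ cone with smooth link, and
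\[
|\nabla^k(\phi-\phi_{\rm cone})|=O(r^{\nu-k})\quad\text{for some $\nu>0$ and all $k\geq0$.}
\]

Cones with holonomy $G_2$ go back to Bryant and Salamon \cite{BS}, and smooth compact examples to Joyce \cite{Joyce}. Whether such cones occur in compact spaces is a long-standing question, important both for M-theory \cite{AW,AcW} and for the boundary of the $G_2$ moduli space. Compact $G_2$ conifolds have a desingularisation theory \cite{Kar} and a deformation theory \cite{KL}, but to our knowledge no example has been found. In the Calabi-Yau case the singular metrics come from the Monge-Amp\`ere equation, and Hein and Sun \cite{HS} proved that they are conical. For $G_2$ one has to glue. This requires a model which contains a conical singularity, but is asymptotic to a simpler geometry at infinity.

Collapsing makes room for such models. Li \cite{Li} described collapsing K3 fibred Calabi-Yau 3-folds by a gluing construction with three length scales. He predicted that a conical singularity in a collapsing family is governed by a model interpolating between two different cones, and this model now exists \cite{LM}. For $G_2$, a related proposal of Joyce and Karigiannis \cite{JK} needs a model which is not known, and Chen's approach to singularities along circles \cite{Chen} meets an infinite dimensional obstruction.

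The model we use is due to Foscolo, Haskins and Nordstr\"om \cite{FHN1}. It has a singularity modelled on the cone over $S^3\times S^3$, and is asymptotic to a circle bundle over the 3-fold node. The idea that it should be a building block for compact examples is theirs; see \cite{FHN2,FHN3} for their non-compact theory. The picture of circle collapse with Atiyah-Hitchin fibres along a real locus comes from type IIA orientifolds \cite{KM}, and Foscolo \cite{Fos} carried out its four dimensional version.

Our main result is the following.

\begin{thm}\label{main}
Compact $G_2$ conifolds with holonomy equal to $G_2$ exist. There is one with $44$ singular points, of which $40$ are modelled on the Bryant-Salamon cone over $S^3\times S^3$, and the others on free quotients of this cone by groups of orders $2,2,2,4$. There is also one with exactly two singular points.
\end{thm}

This follows from a general gluing theorem. Assume that $b_1(Y^\circ)=0$, and that $Y$ has a real polarisation and is smoothable as a polarised variety. Let $\omega$ be the Calabi-Yau metric in the class of the polarisation. We regard $[\omega]$ as a compactly supported class on $Y^\circ$ when forming intersection numbers. The link of a node $y$ is $S^2\times S^3$, and $k_y$ denotes the absolute value of the degree of the Euler class $e(P)$ on $S^2$. Nodes fixed by $\iota$ are called \emph{real}. At a real node the 2-sphere has a preferred orientation (see Section \ref{sec:CY}), and we denote it by $S^2_y$.

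\begin{thm}\label{gluing}
Suppose that $k_y\neq0$ at every node. Let $I$ be a nonempty set of real nodes, not containing all the nodes, such that $e(P)\cdot S^2_y=-4$ for $y\in I$. Suppose there are numbers $v_y>0$ with
\begin{equation}\label{balance}
2\pi\,a\cdot e(P)\cdot[\omega]=\sum_{y\in I}v_y\,(a\cdot S^2_y)\qquad\text{for all }a\in H^2(Y^\circ;\R).
\end{equation}
Then for all small $\epsilon$ there is a compact $G_2$ conifold $(M,\tilde\phi_\epsilon)$ with holonomy $G_2$. Its singular points correspond to the $\iota$-orbits of nodes outside $I$. The link at $y$ is a free quotient of the homogeneous nearly K\"ahler $S^3\times S^3$ by a group of order $2k_y$ if $y$ is real, and of order $k_y$ otherwise. As $\epsilon\to0$ these spaces converge to $(Y,\omega)/\iota$ in the Gromov-Hausdorff sense.
\end{thm}

The ansatz has three length scales. At scale $1$ we see $Y$. The curvature of $P$ obstructs closing up the natural 3-form on $P$, and we cancel the obstruction by smoothing the nodes in $I$, with vanishing spheres of volume $\epsilon v_y$. This produces a second scale $\epsilon^{1/3}$. The partial smoothing does not come from a complex deformation of $Y$. At scale $\epsilon$ we insert Atiyah-Hitchin manifolds along the vanishing spheres, and the Foscolo-Haskins-Nordstr\"om model at the other nodes.

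The error of the ansatz is only a small power of $\epsilon$, so the linear theory must lose almost nothing. We use two devices. First, the closed 3-form and the closed 4-form are treated as independent unknowns. An argument of Joyce then reduces the linearised problem to a Hodge decomposition modulo forms of types $1$ and $7$. Second, we solve this problem in $L^p$ for very large $p$, where changes of scale cost only $\epsilon^{-C/p}$. The solution is built by decomposition and patching, following Sz\'ekelyhidi \cite{Sz} and Li \cite{Li}. However, we eliminate the regions one at a time, so that crude $L^2$ estimates suffice at infinity in the non-compact models.

\begin{rmk}
Constants do not depend on $\epsilon$. Exponents written $C$ or $c$ are positive, may change from line to line, and are also independent of $p$. All constructions are made invariant under $\iota$, and under the finite groups acting on the models, by averaging.
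\end{rmk}

\section{Construction of the ansatz}

\subsection{Conventions}

We refer to \cite[Chapter 10]{Joyce} for $G_2$ linear algebra. A positive 3-form $\phi$ determines a metric, a 4-form $\Theta(\phi)=*\phi$, and splittings $\Lambda^2=\Lambda^2_7\oplus\Lambda^2_{14}$ and $\Lambda^3=\Lambda^3_1\oplus\Lambda^3_7\oplus\Lambda^3_{27}$. The derivative of $\Theta$ is $*(\frac43\pi_1+\pi_7-\pi_{27})$. Hence for any vector field $V$,
\begin{equation}\label{gauge}
L_V\phi+*L_V\Theta(\phi)=(\tfrac73\pi_1+2\pi_7)L_V\phi.
\end{equation}
If $\phi$ is torsion-free and $V=\nabla f$ with $f$ harmonic, then $\nabla V$ is symmetric and trace-free, so the right side vanishes. In that case $L_V\phi$ is exact and coclosed.

A Calabi-Yau structure $(\omega,\Omega)$ in dimension six, and a hyperk\"ahler triple $(\varpi_i)$ in dimension four, give product structures
\begin{align}
\phi&=ds\wedge\omega+\re\Omega,&\Theta&=\tfrac12\omega^2-ds\wedge\im\Omega,\label{prodCY}\\
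\phi&=e^{123}-\textstyle\sum e^i\wedge\varpi_i,&\Theta&=\tfrac12\varpi_1^2-\textstyle\sum e^{jk}\wedge\varpi_i.\label{prodHK}
\end{align}
Here $e^i$ is an orthonormal coframe in dimension three, and $(ijk)$ is cyclic.

We often use radial primitives. Suppose a metric on $[r_1,r_2)\times L$ is uniformly equivalent to $dr^2+g_r$, where $g_r\leq Cg_{r'}$ for $r\leq r'$. For a closed form $\zeta$ put $K\zeta=\int_{r_1}^r i_{\partial_r}\zeta\,dr$. Then
\begin{equation}\label{radial}
\zeta=\zeta|_{\{r_1\}\times L}+dK\zeta,\qquad |K\zeta|(r,x)\leq C\int_{r_1}^r|\zeta|(t,x)\,dt.
\end{equation}
Derivatives of $K\zeta$ are estimated by differentiating under the integral. On a fixed model space, the notation $O(r^a)$ includes the bounds $O(r^{a-k})$ on $k$-th derivatives.

\subsection{The nodal metric and the Stenzel metric}\label{sec:CY}

Let $Q_0=\{\sum z_i^2=0\}\subset\C^4$ carry its standard Calabi-Yau cone structure $(\omega_0,\Omega_0)$. The radius $r$ is proportional to $|z|^{2/3}$, and $\Omega_0$ is a positive multiple of the residue form. The directions of $\re z$ and $\im z$ identify the link $\Sigma$ with the unit tangent bundle of $S^3$.

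On $Y$ we have $\iota^*\omega=-\omega$ by uniqueness. Choose $\Omega$ so that $(\omega,\Omega)$ is a Calabi-Yau structure and $\iota^*\Omega=\overline\Omega$.

\begin{lem}\label{charts}
Each node has a holomorphic chart in $Q_0$ in which $(\omega,\Omega)=(\omega_0,\Omega_0)+O(r^c)$. The charts can be chosen so that $\iota$ is given by $z\mapsto\bar z$.
\end{lem}

\begin{proof}
The main theorem of \cite{HS} gives a chart with $\omega=\omega_0+O(r^c)$, and a scalar rotation fixes the phase of $\Omega$. At conjugate nodes we take conjugate charts.

At a real node, the real Morse lemma gives another chart in which $\iota$ is antilinear. Replacing the transition map by its linear part changes the metric by $O(r^{3/2})$. So we may assume that $\iota$ is antilinear in the Hein-Sun chart. It is then an isometry of the cone, hence of the form $z\mapsto e^{\sqrt{-1}t}B\bar z$ with $B\in O(4)$ and $B^2=1$. Its fixed point is isolated, so $B=\pm1$. A scalar rotation now turns $\iota$ into $z\mapsto\bar z$. Then $\Omega$ is asymptotic to $\pm\Omega_0$, and a real reflection fixes the sign.
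\end{proof}

We extend $r$ to a positive $\iota$-invariant function on $Y^\circ$. Near each node, radial integration from the vertex gives
\[
\omega=d\alpha,\qquad\Omega=d\beta,\qquad\alpha,\beta=O(r).
\]

Let $(\omega_Q,\Omega_Q)$ be the Stenzel structure \cite{St} on $Q=\{\sum z_i^2=1\}$. The fixed locus of conjugation is a special Lagrangian round sphere $S$. We identify $Q\setminus S$ with $(0,\infty)\times\Sigma$, using the distance $r$ to $S$ and the directions of $\re z$ and $\im z$. At infinity,
\[
(\omega_Q,\Omega_Q)=(\omega_0,\Omega_0)+O(r^{-1}).
\]
Orient $S$ by $\re\Omega_Q$, and let $\upsilon$ be the pullback of its invariant volume form of total mass one. Radial integration from $S$ gives
\[
\omega_Q=d\alpha_Q,\qquad\Omega_Q=\Vol(S)\,\upsilon+d\beta_Q.
\]
Here $\alpha_Q$ and $\beta_Q$ are $O(r)$, and at infinity they differ from the conical primitives by $O(1)$.

Let $e_i$ be an oriented orthonormal left invariant frame on $S$, and let $x^i$ be the normal coordinates defined by $Je_i$. Near $S$,
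\begin{equation}\label{nearS}
\omega_Q=\sum e^i\wedge dx^i+O(r),\qquad\Omega_Q=\bigwedge_i(e^i+\sqrt{-1}\,dx^i)+O(r).
\end{equation}
This identifies $\Sigma$ with $S^2\times S$. The sphere $S^2_y$ of the introduction is the first factor, oriented as the boundary of a ball in $(x^1,x^2,x^3)$. The complex orientation is $dx^{123}\wedge e^{123}$. Thus if $\Sigma$ is oriented as the boundary of a tube around $S$,
\begin{equation}\label{orient}
\int_\Sigma a\wedge\upsilon=a\cdot S^2_y\qquad\text{for }a\in H^2(\Sigma).
\end{equation}

\subsection{Geometry of the collapsed models}\label{sec:models}

Choose a connection form $\theta$ on $P$, with period $2\pi$ on the fibres, whose curvature $F=d\theta$ is pulled back from a harmonic form on $\Sigma$ near each node. Our convention is $e(P)=[F]/2\pi$. Replacing $\theta$ by $\frac12(\theta-\iota^*\theta)$, we have $\iota^*\theta=-\theta$.

\medskip\noindent\textbf{The conically singular model.}
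Let $\varsigma_i,\varsigma_i'$ be the standard left invariant coframes on the factors of $S^3\times S^3$. By \cite[Theorem A]{FHN1} there is a torsion-free $G_2$-structure
\[
\phi_N=d\big(a(r)(\varsigma_1\wedge\varsigma_1'+\varsigma_2\wedge\varsigma_2')+b(r)\,\varsigma_3\wedge\varsigma_3'\big)
\]
on $N=(0,\infty)\times S^3\times S^3$, with $r$ the arclength parameter, such that
\begin{equation}\label{FHN}
\phi_N=\begin{cases}\phi_0+O(r^c),&r\to0,\\
\theta_N\wedge\omega_0+\re\Omega_0+O(r^{-c}),&r\to\infty.\end{cases}
\end{equation}
Here $(N_0,\phi_0)$ is the Bryant-Salamon cone. The map $N\to Q_0\setminus\{0\}$ is the quotient by the diagonal circle acting on the right, and its Euler class is a generator. The form $\theta_N$ is a constant multiple of the connection form with harmonic curvature. The constant can be prescribed by scaling.

\begin{lem}\label{matchN}
Near a node $y\notin I$, the pair $(P,\theta)$ can be identified with $N/\Z_{k_y}$ so that \eqref{FHN} holds with $\theta_N=\theta$. If $y$ is real, then $\iota$ preserves $\phi_N$.
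\end{lem}

\begin{proof}
For a real reflection $B$, the map $z\mapsto\sqrt{-1}Bz$ preserves $(\omega_0,\Omega_0)$ and acts by $-1$ on $H^2(\Sigma)$. So we can match the Euler classes, and hence the curvatures. Since $\Sigma$ is simply connected, the connections are isomorphic.

Right multiplication by a diagonal Weyl element preserves $\phi_N$ and reverses $\theta$. It therefore induces an antiholomorphic isometry of $Q_0$ which commutes with $SO(4)$ and preserves $\re\Omega_0$. Such a map is $z\mapsto\pm\bar z$. As $-1\in SO(4)$, conjugation has a lift which preserves $\phi_N$ and reverses $\theta$. Any other lift reversing $\theta$ differs from this one by a constant rotation of the fibres.
\end{proof}

We write $N_y$ for $N/\Z_{k_y}$, further divided by $\iota$ if $y$ is real. These quotients are free, because $\iota$ is free on $\Sigma$.

\medskip\noindent\textbf{The Atiyah-Hitchin manifold.}
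This is a complete hyperk\"ahler 4-manifold $A$ which retracts onto $\R\PP^2$; see \cite{AH} and \cite[Section 3]{Fos}. Its end is the quotient of a circle bundle over $\{x\in\R^3:r=|x|\geq r_0\}$ by an involution which covers $x\mapsto-x$ and reverses the circles. On the end,
\begin{equation}\label{AH}
\varpi_i=\theta_A\wedge dx^i+\Big(1-\frac2r\Big)dx^j\wedge dx^k+O(r^{-3}),\qquad\frac1{2\pi}\int_{S^2}d\theta_A=-4,
\end{equation}
and the curvature is $O(r^{-3})$. The sign of the degree follows from $d\varpi_i=0$. We extend $r$ over the core with values in $[1,r_0]$. Since $H^2(A;\R)=0$, \eqref{radial} gives $\varpi_i=d\alpha_i$ with $\alpha_i=O(r)$.

For $y\in I$, the restriction of $P$ to $\Sigma=S^2\times S$ is isomorphic to the pullback of the bundle in \eqref{AH}, since the degrees agree. The two involutions differ by an $\iota$-invariant map $\Sigma\to U(1)$. This has an invariant square root, so the isomorphism can be chosen to match the involutions. Then $\theta-\theta_A$ is a fixed 1-form on $\Sigma$.

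\subsection{Closed forms on the circle bundle}

Set $v_y=0$ for $y\notin I$.

\begin{lem}\label{tau}
There are $\iota$-invariant forms $\tau,\hat\tau$ on $Y^\circ$ with $d\tau=-F\wedge\omega$ and $d\hat\tau=F\wedge\im\Omega$, such that near each node $y$,
\[
\tau=-F\wedge\alpha+v_y\upsilon,\qquad\hat\tau=F\wedge\im\beta.
\]
\end{lem}

\begin{proof}
Extend the local expressions for $\tau$ to a form $\tau_0$. Then $d\tau_0+F\wedge\omega$ is closed and compactly supported. Let $a$ be a closed 2-form which is pulled back from the link near each node. By Stokes' theorem and \eqref{orient},
\[
\int a\wedge(d\tau_0+F\wedge\omega)=-\sum_y v_y\,(a\cdot S_y^2)+2\pi\,a\cdot e(P)\cdot[\omega],
\]
since the boundary terms involving $\alpha$ are $O(r^2)$. This vanishes by \eqref{balance}. By Poincar\'e duality we can correct $\tau_0$ by a compactly supported form. For $\hat\tau$ the obstruction lies in $H^5_c(Y^\circ)=H^1(Y^\circ)^*=0$.
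\end{proof}

We obtain closed $\iota$-invariant forms on $P$,
\[
\phi'=\epsilon\theta\wedge\omega+\re\Omega+\epsilon\tau,\qquad\chi'=\tfrac12\omega^2-\epsilon\theta\wedge\im\Omega+\epsilon\hat\tau.
\]
Near a node they read
\begin{equation}\label{local}
\phi'=\epsilon v_y\upsilon+d(\re\beta-\epsilon\theta\wedge\alpha),\qquad
\chi'=d(\tfrac12\alpha\wedge d\alpha+\epsilon\theta\wedge\im\beta).
\end{equation}

For $y\in I$, define $\lambda=\lambda_y\sim\epsilon^{1/3}$ by $\lambda^3\Vol(S)=\epsilon v_y$. A subscript $\lambda$ denotes the Stenzel data with all lengths, including $r$, multiplied by $\lambda$. Where $r\sim\lambda^{1/2}$ we have
\[
\alpha-\alpha_\lambda,\ \beta-\beta_\lambda=O(r^{1+c}+\lambda),\qquad\epsilon v_y\upsilon=O(\lambda^3r^{-3}).
\]
In \eqref{local} we interpolate between $(\alpha,\beta)$ for $r\geq2\lambda^{1/2}$ and $(\alpha_\lambda,\beta_\lambda)$ for $r\leq\lambda^{1/2}$, keeping the names $\phi',\chi'$. The forms remain closed, and the interpolation error is $O(\epsilon^c)$.

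Both in the metric of $Y$ and in the scaled Stenzel metric, $|F|\leq Cr^{-2}$. Consequently $(\phi',\chi')$ agrees with \eqref{prodCY} up to $O(\epsilon/r+\epsilon^c)$. Here $ds$ is replaced by $\epsilon\theta$, and the Calabi-Yau structure is $(\omega_\lambda,\Omega_\lambda)$ for $r\leq\lambda^{1/2}$ near $I$, and $(\omega,\Omega)$ elsewhere.

\subsection{Inserting the models}

Multiply lengths in $N_y$ and $A$ by $\epsilon$. For each $y\in I$, remove $\{r<r_0\epsilon\}$ from $P/\iota$ and attach the product of $S$ with the core of $A$, using Section \ref{sec:models}. This defines $M^\circ$. Adding one point to each remaining end defines $M$. Put $\ell=\min(r,\epsilon)$. On $M^\circ$, the notation $O(\cdot)$ includes the same bound for $\ell^k\nabla^k$ for each $k$.

\begin{prop}\label{ansatz}
There are $c_0>0$ and closed forms $\phi,\chi$ on $M^\circ$ such that $\phi$ is positive, has uniformly bounded geometry at scale $\ell$, and satisfies
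\[
\chi-\Theta(\phi)=O(\epsilon^{c_0}).
\]
The forms are circle invariant for $r\geq2\epsilon^{2/3}$, and compare with the models as follows.
\begin{enumerate}
\item Near $y\notin I$, for $r\leq\epsilon^{2/3}$, they are the torsion-free pair of the scaled $N_y$.
\item Near $y\in I$, for $r\leq\epsilon^{2/3}$, we have $\phi=e^{123}-\sum e^i\wedge\varpi_i+O(\epsilon^c)$, with $S$ scaled by $\lambda$ and $A$ by $\epsilon$.
\item Near $y\in I$, for $r_0\epsilon\leq r\leq\lambda^{1/2}$,
\[
\phi=\epsilon\theta\wedge\omega_\lambda+\re\Omega_\lambda+O((\epsilon/r)^c+\epsilon^c).
\]
\item Put $r_y=\lambda$ for $y\in I$ and $r_y=\epsilon$ otherwise. Near $y$, for $r\geq r_y$,
\[
\phi=\epsilon\theta\wedge\omega+\re\Omega+O((r_y/r)^c+\epsilon^c).
\]
Away from the nodes the error in this formula is $O(\epsilon)$.
\end{enumerate}
\end{prop}

\begin{proof}
We first define closed inner forms $(\phi'',\chi'')$ for $r\leq2\epsilon^{2/3}$. For $y\notin I$ take the torsion-free pair of $N_y$. Both forms are exact, the second because $H^4(S^3\times S^3)=0$. For $y\in I$ we have $e^{123}=\epsilon v_y\upsilon$ after scaling, and we take
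\[
\phi''=\epsilon v_y\upsilon+d\Big(\sum e^i\wedge\alpha_i\Big),\qquad
\chi''=d\Big(\tfrac12\alpha_1\wedge\varpi_1-\sum e^{jk}\wedge\alpha_i\Big).
\]
Since $de^i=O(\lambda^{-1})$, these agree with \eqref{prodHK} up to $O(r/\lambda)=O(\epsilon^{1/3})$.

On the neck $r_0\epsilon\leq r\leq2\epsilon^{2/3}$, the differences $\phi'-\phi''$ and $\chi'-\chi''$ are $O((\epsilon/r)^c+\epsilon^c)$. This follows from Lemmas \ref{charts} and \ref{matchN} if $y\notin I$, and from \eqref{nearS} and \eqref{AH} if $y\in I$. By \eqref{local}, the restrictions of these differences to $\{r=r_0\epsilon\}$ have primitives of size $O(\epsilon)$. Taking $c<1$, \eqref{radial} extends these to primitives on the neck of size $O(r(\epsilon/r)^c+r\epsilon^c)$.

Multiply these primitives by a cutoff function which vanishes for $r\leq\epsilon^{2/3}$ and equals one for $r\geq2\epsilon^{2/3}$, and add their differentials to $(\phi'',\chi'')$. The result joins $(\phi',\chi')$, with cutoff error $O(\epsilon^c)$. All the assertions follow.
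\end{proof}

\begin{rmk}
Taking $a=e(P)$ in \eqref{balance} gives $2\pi\,e(P)^2\cdot[\omega]=-4\sum v_y$. The Hodge index theorem makes the left side negative. Thus it is the negative mass of $A$ that allows the ansatz to close up.
\end{rmk}

\subsection{Weighted Sobolev spaces on $M$}

A homogeneous form on a cone has \emph{rate} $\mu$ if its norm is homogeneous of degree $\mu$. The rates of homogeneous solutions of $d+d^*$ form a discrete set, the set of indicial roots. Fix $\nu>0$ smaller than the exponent in \eqref{FHN}, such that $N_0$ has no indicial root in $(0,\nu]$. Take $p>7$ so large that $Q_0$ has no indicial root in $[-6/p,0)$. For $k=0,1$ set
\[
\norm{\psi}_k=\sum_{j\leq k}\Big(\int_{M^\circ}\big|(\ell/\epsilon)^{-\nu}\ell^j\nabla^j\psi\big|^p\,\ell^{-7}\,dV\Big)^{1/p}.
\]
By bounded geometry, $|\psi|\leq C(\ell/\epsilon)^\nu\norm{\psi}_1$, and $\norm{\cdot}_1$ is an algebra norm with a uniform constant.

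At each singular point fix a cutoff function of $r/\epsilon$, supported in $\{r\leq\epsilon\}$ and equal to one near the point. Let $a$ range over linear combinations of these functions. Let $\mathcal W$ be a finite dimensional space of smooth compactly supported sections of $\Lambda^3_1\oplus\Lambda^3_7$, to be chosen below. Define $\mathcal S_k$ to be the space of triples $(\gamma,\sigma,w)$, where $w\in\mathcal W$ and
\[
\gamma=\gamma'+a\phi,\qquad\sigma=\sigma'-a*\phi
\]
are closed forms of degrees $3$ and $4$. The norm is $\norm{\gamma'}_k+\norm{\sigma'}_k+\sup|a|+\norm{w}_1$.

\section{Inverting the linearised operator}

We first solve the linear problem on each model space, and then patch the solutions together. The outcome is the following.

\begin{prop}\label{linear}
Let $\kappa>0$. If $p$ is large enough and then $\epsilon$ is small enough, one can choose $\mathcal W$ so that
\[
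T(\gamma,\sigma,w)=\gamma+*\sigma+w
\]
has a linear right inverse $\mathcal R$, from 3-forms with the norm $\norm{\cdot}_1$ to $\mathcal S_1$, with $\norm{\mathcal R}\leq\epsilon^{-\kappa}$.
\end{prop}

\subsection{Harmonic analysis on the two cones}

The $L^2$ Hodge decomposition of a bounded form can be unbounded at a conical point. We show that the unbounded terms are Lie derivatives, so that \eqref{gauge} removes them.

\begin{lem}\label{cone6}
Let $\zeta$ be an exact, coclosed, homogeneous real form of rate $\mu\in(-3,0)$ on $Q_0^\circ=Q_0\setminus\{0\}$. If $\zeta$ is a 2-form, it vanishes. If $\zeta$ is a 3-form, then $\zeta=L_{\nabla f}\re\Omega_0$, where $f$ is the real part of a linear function of $z$.
\end{lem}

\begin{proof}
The Hodge Laplacian preserves the $SU(3)$-type decomposition. It equals the rough Laplacian on summands isomorphic to the trivial or the cotangent bundle. The norm of such a component of $\zeta$ is therefore subharmonic. Integrating over the link and using $\mu(\mu+4)<0$, we see that it vanishes. Hence $\zeta$ is a primitive $(1,1)$-form, or the real part of a primitive $(2,1)$-form $\zeta'$.

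A homogeneous harmonic function on $Q_0^\circ$ of degree in $(-1,2)$ is pluriharmonic \cite[Theorem 2.14]{HS}. It is thus a constant or the real part of a linear function of $z$.

Suppose $\zeta$ is a 2-form. The node has depth three, so $H^1(Q_0^\circ,\mathcal O)=0$, and $\zeta=\sqrt{-1}\partial\bar\partial u$ with $u$ harmonic. In the expansion of $u$ into homogeneous harmonic functions, only the term of degree $\mu+2$ can contribute to $\zeta$. This term is pluriharmonic, so $\zeta=0$.

Suppose $\zeta$ is a 3-form. The Hodge star acts on primitive $(2,1)$-forms by an imaginary constant, so $\zeta'$ is closed. Contraction with $\Omega_0$ identifies $H^{2,1}_{\bar\partial}(Q_0^\circ)$ with $H^1(Q_0^\circ,T)$, which is the space of first order deformations of the node \cite{Schl}. This is a line of weight $-2$ under $z\mapsto tz$, while $\Omega_0$ has weight $2$. So dilations act trivially on $H^{2,1}_{\bar\partial}(Q_0^\circ)$. They act on $\zeta'$ with weight $\mu+3\neq0$. It follows that $\zeta'=\bar\partial(i_V\Omega_0)$ for some real vector field $V$.

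The field $[r\partial_r,V]-\mu V$ is holomorphic. Holomorphic vector fields on $Q_0^\circ$ are convergent sums of terms of nonnegative weight, and $\mu<0$. Subtracting one from $V$, we may therefore assume that $[r\partial_r,V]=\mu V$. Now $\zeta'-L_V\Omega_0$ is a holomorphic $(3,0)$-form of negative rate, so it vanishes.

Differentiating $\omega_0\wedge\Omega_0=0$ and the volume normalisation along $V$ shows that $L_V\omega_0$ is primitive of type $(1,1)$. It is exact, hence also coclosed, and it vanishes by the first case. Thus $V=J\nabla u$ for some function $u$. Since $L_V\Omega_0$ has no $(3,0)$ part, $u$ is harmonic, and up to a constant it is homogeneous of degree $\mu+2$. So $V=\nabla f$ with $f$ as claimed.
\end{proof}

The next lemma is in the spirit of \cite{KL}. It uses the following spectral fact. On the homogeneous nearly K\"ahler $S^3\times S^3$ of scalar curvature $30$, no nonzero coclosed primitive $(1,1)$-form is an eigenform of the Hodge Laplacian with eigenvalue in $(0,12]$. See \cite{MS} for the eigenvalue $12$, and \cite{KL,Schw} for the smaller ones.

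\begin{lem}\label{cone7}
An exact, coclosed, homogeneous 3-form of rate $\mu\in[-\frac72,0]$ on $N_0$ equals $L_{\nabla f}\phi_0+a\phi_0$. Here $f$ is harmonic and homogeneous of degree $\mu+2$, and $a$ is a constant which vanishes unless $\mu=0$.
\end{lem}

\begin{proof}
Write the form as $\zeta=r^{\mu+3}(r^{-1}dr\wedge b+b')$, with $b,b'$ forms on the link. The equations are
\[
db=(\mu+3)b',\quad db'=0,\quad d^*b'=(\mu+4)b,\quad d^*b=0.
\]
If $\mu=-3$, then $b=0$, and $b'$ is harmonic and exact, so $\zeta=0$. Otherwise $\Delta b=(\mu+3)(\mu+4)b$, so we may assume $\mu>-3$. The eigenvalue then lies in $(0,12]$.

The 2-form $r^{\mu+3}b$ is coclosed, with differential $(\mu+3)\zeta$, so it is harmonic. Its $\Lambda^2_7$ component corresponds to a harmonic 1-form $W$ of rate $\mu+1\in(-2,1]$. If $W=0$ then $b$ is primitive of type $(1,1)$, and vanishes by the spectral fact. So $\zeta\mapsto W$ is injective.

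On a Ricci-flat cone, a harmonic 1-form with rate in this range is the differential of a homogeneous harmonic function, plus, at rate one only, a multiple of $r\,dr$ and the dual of a Killing field of the link (\cite[Section 7]{CT}, \cite[Section 2]{HS}). A Killing field $X$ preserves $\phi_0$, since the holonomy is $G_2$. So $i_X\phi_0$ is closed, and is exact on $S^3\times S^3$. It is therefore $L^2$-orthogonal to $b$ on the link, which says that $W$ is orthogonal to $X$. Hence $W$ has no Killing part.

The space of forms $\zeta$ thus has dimension at most that of the space of nonconstant homogeneous harmonic functions of degree $\mu+2$, plus one if $\mu=0$. The forms in the statement attain this dimension. Indeed $L_{\nabla f}\phi_0$ has type $27$, and is nonzero for nonconstant $f$ because $N_0$ has no parallel vector field.
\end{proof}

We now work near a node of $Y$, with $(n,\mu)=(6,-6/p)$, or near the vertex of $N$, with $(n,\mu)=(7,\nu)$. In the first case we use $s$-independent forms $ds\wedge\gamma_2+\gamma_3$ on $\R\times Y^\circ$ with the structure \eqref{prodCY}. Norms are taken on $Y^\circ$, and exactness refers to both components. In the next lemma and in Section \ref{sec:three}, $\phi$ denotes the torsion-free structure of the model. Let $L^p_\mu$ be the space with norm $\lVert r^{-\mu-n/p}\psi\rVert_{L^p}$.

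\begin{lem}\label{asymptotics}
There is a finite dimensional space $\mathcal H$ of harmonic functions near the singular point with the following property. Suppose $\psi\in L^p_\mu$, and $\gamma\in L^2$ is an exact 3-form with $d^*\gamma=d^*\psi$. Then on a smaller neighbourhood
\[
\gamma=L_{\nabla f}\phi+a\phi+\gamma',\qquad
\norm{f}_{\mathcal H}+|a|+\norm{\gamma'}_{L^p_\mu}\leq C(\norm{\gamma}_{L^2}+\norm{\psi}_{L^p_\mu}).
\]
Here $f\in\mathcal H$ and $a\in\R$ depend linearly on $\gamma$, and $a=0$ if $n=6$.
\end{lem}

\begin{proof}
Each nonconstant homogeneous harmonic function in Lemmas \ref{cone6} and \ref{cone7} is the leading term of a harmonic function on a small neighbourhood, by local solvability of the Poisson equation in weighted spaces. Let $\mathcal H$ be spanned by such extensions of a basis.

We apply the theory of \cite{LMc} to $(d+d^*)\gamma=d^*\psi$; it extends to right hand sides of Sobolev order $-1$ by duality. Interior estimates give $\gamma\in L^p_{-n/2}$. Starting just below $-n/2$, we can raise the weight until we reach an indicial root. There $\gamma$ is the sum of a homogeneous solution on the cone and a term of better weight. No logarithms occur, since the tangential part of $d+d^*$ is self-adjoint. A term of rate $-n/2$ is excluded because $\gamma\in L^2$.

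The homogeneous term is a limit of rescalings of $\gamma$, so it is an exact and coclosed 3-form. By the two preceding lemmas it is the leading term of $L_{\nabla f}\phi+a\phi$ for some $f\in\mathcal H$. This form is itself exact and coclosed near the singular point, so we subtract it and continue. After finitely many steps, each with its estimate, we reach the weight $\mu$.
\end{proof}

\subsection{Harmonic analysis for $Y$, $N$ and $Q$}\label{sec:three}

On any of these spaces, let $\Pi$ be the $L^2$ projection onto the closure of $dC_c^\infty$. For $\psi\in L^2$, the form $\gamma=\Pi\psi$ is closed and has zero periods, so it is exact. The form $\sigma=*(\psi-\gamma)$ is closed, and $\psi=\gamma+*\sigma$. On $\R\times Y^\circ$ and $\R\times Q$ we apply $\Pi$ to the two components of an $s$-independent form, and write
\begin{equation}\label{components}
\gamma=ds\wedge\gamma_2+\gamma_3,\qquad\sigma=ds\wedge\sigma_3+\sigma_4.
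\end{equation}
The involution acts on these products by $(-1,\iota)$.

For radial integration from a node of $Y$ or from $S\subset Q$, \eqref{radial} gives $|K\zeta|/r\leq C\int_0^1|\zeta|(tr,\cdot)\,dt$. The map $r\mapsto tr$ distorts volume by at most $Ct^{-6}$. Since $p>6$, we get
\begin{equation}\label{hardyp}
\norm{K\zeta/r}_{L^p}\leq C\norm{\zeta}_{L^p}.
\end{equation}

\begin{lem}\label{solveY}
Every $s$-independent 3-form $\psi\in L^p$ on $\R\times Y^\circ$ can be written linearly as $\gamma+*\sigma+w$, with the following properties.
\begin{enumerate}
\item The form $w$ lies in a fixed finite dimensional space of smooth sections of $\Lambda^3_1\oplus\Lambda^3_7$, supported away from the nodes.
\item Each of the four forms $\zeta$ in \eqref{components} equals $db_\zeta+h_\zeta$, where $h_\zeta$ lies in a fixed finite dimensional space of smooth, closed, compactly supported forms. Moreover $h_{\gamma_2}=0$.
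\item The $L^p$ norms of $w$, $\zeta$, $b_\zeta/r$ and $h_\zeta$ are at most $C\norm{\psi}_{L^p}$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with $\gamma=\Pi\psi$, and take $f$ from Lemma \ref{asymptotics} at each node. Let $V$ be the sum of the fields $\nabla f$ multiplied by fixed cutoff functions. Subtract $(L_V\phi,L_V\Theta(\phi))$ from $(\gamma,\sigma)$. By \eqref{gauge} this creates a term $w$ as in (1). The new forms are closed and bounded in $L^p$, and $\gamma_2$ remains exact.

Near a node, the pullback of $\zeta\in L^p$ by $r\mapsto tr$ tends to zero as $t\to0$, so $\zeta=dK\zeta$. Subtracting the differential of a cutoff of $K\zeta$ leaves a closed form supported in a fixed compact set. This is the sum of a representative $h_\zeta$ of its class in $H^*_c(Y^\circ)$ and the differential of a compactly supported form, with $L^p$ bounds. Together with \eqref{hardyp} this proves (3). Finally $H^2_c(Y^\circ)\to H^2(Y^\circ)$ is injective because $H^1(\Sigma)=0$, so $h_{\gamma_2}=0$.
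\end{proof}

The infinite ends of $N$ and $Q$ are Ricci-flat with curvature $O(r^{-2})$, and the ball of radius $r/4$ about a point there has volume comparable to $r^6$. If $\psi$ is supported in $\{r\leq R\}$ with $R$ large, then $\gamma=\Pi\psi$ is harmonic for $r>R$. The mean value inequality gives
\begin{equation}\label{decay}
|\gamma|=|\sigma|\leq Cr^{-3}\norm{\psi}_{L^2}\qquad\text{for }r\geq2R.
\end{equation}

\begin{lem}\label{solveN}
On $N$, use the norm $L^p_\nu$ for $r\leq1$ and $L^p$ for $r\geq1$, and fix a cutoff function $\eta$ equal to one near the vertex. Let $\psi$ be supported in $\{r\leq R\}$, and let $R'\geq2R$. Then there are closed forms $\gamma,\sigma$ supported in $\{r\leq2R'\}$, a constant $a$, and a form $w$ in a fixed finite dimensional space of smooth compactly supported sections of $\Lambda^3_1\oplus\Lambda^3_7$, all linear in $\psi$, such that
\begin{gather*}
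\norm{\gamma-a\eta\phi}+\norm{\sigma+a\eta*\phi}+|a|+\norm{w}\leq CR^C\norm{\psi},\\
\norm{\psi-\gamma-*\sigma-w}\leq CR^CR'^{-1+6/p}\norm{\psi}.
\end{gather*}
\end{lem}

\begin{proof}
We have $\norm{\psi}_{L^2}\leq CR^3\norm{\psi}$. Take $\gamma=\Pi\psi$, and subtract Lie derivatives near the vertex as in the previous proof. Lemma \ref{asymptotics} and interior estimates on unit balls give the first bound, with $\psi=\gamma+*\sigma+w$.

It remains to cut off. The restrictions of $\gamma$ and $\sigma$ to $\{r=2R\}$ are exact, the latter because $H^4(S^3\times S^3)=0$. The metric on this hypersurface is equivalent to a fixed one up to a power of $R$, so the restrictions have primitives bounded by $CR^C\norm{\psi}$. By \eqref{radial} and \eqref{decay}, these extend to primitives on $\{r\geq2R\}$ with the same bound. Cutting them off between $R'$ and $2R'$ gives the stated error.
\end{proof}

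\begin{lem}\label{solveQ}
Let $\psi\in L^p$ be an $\iota$-invariant, $s$-independent 3-form on $\R\times Q$, supported in $\{\varrho\leq r\leq R\}$, where $0<\varrho<1$. Then $\psi=\gamma+*\sigma$ linearly, and each of the four forms $\zeta$ in \eqref{components} equals $dK\zeta$, except that $\gamma_3=d(K\gamma_3+b_0)$ with $b_0$ pulled back from $S$. For $R'\geq2R$, the quantities
\[
\norm{\zeta}_{L^p},\quad\norm{K\zeta/r}_{L^p},\quad\varrho^{6/p}\norm{b_0}_{W^{1,p}(S)},\quad R'^{-6/p}\norm{K\zeta}_{L^p(R'\leq r\leq2R')}
\]
are at most $CR^C\norm{\psi}_{L^p}$.
\end{lem}

\begin{proof}
Take $\gamma=\Pi\psi$. The first bound follows from the $L^2$ bound and interior estimates, and the second from \eqref{hardyp}. The fourth follows from \eqref{radial}, using the $L^p$ bound for $r\leq2R$ and \eqref{decay} beyond.

Each $\zeta$ is harmonic for $r<\varrho$, so $\sup_S|\zeta|\leq C\varrho^{-6/p}\norm{\zeta}_{L^p}$. The difference $\zeta-dK\zeta$ is the pullback of $\zeta|_S$. The forms $\gamma_2$ and $\sigma_3$ are odd under $\iota$, which fixes $S$, so their restrictions vanish. The restriction of $\sigma_4$ vanishes by degree. Finally $\gamma_3|_S$ is exact, and we solve $db_0=\gamma_3|_S$ on $S$.
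\end{proof}

\subsection{Harmonic analysis for $S^1\times\R^6$ and $A\times\R^3$}

\begin{lem}\label{hardyA}
Compactly supported forms on $A$ satisfy $\norm{u/r}_{L^2}\leq C\norm{(d+d^*)u}_{L^2}$.
\end{lem}

\begin{proof}
The end has cubic volume growth. The radial Hardy inequality and the Weitzenb\"ock formula give
\[
c\norm{u/r}_{L^2}^2\leq\norm{\nabla u}_{L^2}^2\leq\norm{(d+d^*)u}_{L^2}^2+C\int r^{-3}|u|^2.
\]
If the lemma fails, Rellich's theorem therefore yields a nonzero closed and coclosed form $u$ with $u/r\in L^2$. By the mean value inequality, $u\to0$ at infinity. On a hyperk\"ahler 4-manifold the curvature term in the Weitzenb\"ock formula acts only on anti-self-dual 2-forms. All other components of $u$ vanish by the maximum principle.

For closed anti-self-dual forms, $|\nabla u|^2\geq\frac32|\nabla|u||^2$ \cite{Sea}. Hence $|u|^{1/2}$ is a subsolution of $\operatorname{div}\nabla+Cr^{-3}$. For large $r$, both $r^{-4/5}$ and $1+r^{-1/2}$ are positive supersolutions. Comparison gives $|u|\leq Cr^{-8/5}$, so $u\in L^2$. The $L^2$ harmonic forms on the double cover of $A$ are spanned by Sen's form, which is odd under the deck transformation \cite{Hit}. So $u=0$, a contradiction.
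\end{proof}

\begin{lem}\label{solveprod}
Let $\psi\in L^p$ be a 3-form on $X\times\R^m$. Suppose either that $(X,m)=(S^1,6)$, that $\psi$ has zero average over the circle and $R=1$; or that $(X,m)=(A,3)$ and $\psi$ is supported in $\{r\leq R\}$. Then $\psi=db+*db'$ linearly, with
\[
\norm{b}_{W^{1,p}}+\norm{b'}_{W^{1,p}}\leq CR^C\norm{\psi}_{L^p}.
\]
\end{lem}

\begin{proof}
By the spectral gap on the circle, or by Lemma \ref{hardyA} and duality, $\psi=\Delta_X^{1/2}\psi'$ with
\[
\norm{\psi'}_{L^p(\R^m;L^2(X))}\leq CR^C\norm{\psi}_{L^p}.
\]
Under Fourier transform in $\R^m$, the operator $d+d^*$ becomes a self-adjoint operator $D_\xi$, affine in $\xi$, with $D_\xi^2=\Delta_X+|\xi|^2$. Put
\[
\mathsf m(\xi)=D_\xi\,\Delta_X^{1/2}(\Delta_X+|\xi|^2)^{-1}.
\]
The spectral theorem gives $\lVert\partial_\xi^j\mathsf m\rVert\leq C_j|\xi|^{-|j|}$ on $L^2(X)$. By the Hilbert space valued Mikhlin theorem \cite[Theorem 6.1.6]{BL}, this multiplier is bounded on $L^p(\R^m;L^2(X))$.

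Applying it to $\psi'$ gives a solution of $(d+d^*)u=\psi$ in this space, with components of degrees $2$ and $4$. Since $p\geq2$, the sum of $\norm{u}_{L^2(B)}^p$ over a bounded overlap cover by unit balls $B$ is controlled by $\norm{u}^p_{L^p(\R^m;L^2(X))}$. Interior estimates now bound $u$ in $W^{1,p}$. Take $b$ to be the degree $2$ part, and $b'$ to be the Hodge dual of the degree $4$ part, with the appropriate sign.
\end{proof}

\subsection{Decomposition and patching}

We now prove Proposition \ref{linear}. It suffices to find a right inverse from the norm $\norm{\cdot}_0$ to $\mathcal S_0$. Indeed, if $T(\gamma,\sigma,w)=\psi$, then $(d+d^*)\gamma=d^*(\psi-w)$. Interior estimates at scale $\ell$ then control $\norm{\gamma'}_1$, and hence $\norm{\sigma'}_1$.

Put $R_j=\epsilon^{-\delta_j}$, where
\begin{equation}\label{hierarchy}
1/p\ll\delta_1\ll\delta_2\ll\delta_3\ll\min(\kappa,c_0)
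\end{equation}
are chosen from right to left. We write $\lesssim$ for an inequality up to a factor $C\epsilon^{-C/p}$. When we rescale a model, we also rescale forms so that their pointwise norms are unchanged. Passing between $\norm{\cdot}_0$ and the norm on a model then costs only such a factor.

Let $U=\{r\geq R_1\epsilon\}$, and let $U_I$ be the part of $U$ near the nodes in $I$ where $r\leq R_1\lambda$. Consider the following spaces of 3-forms, all with the norm $\norm{\cdot}_0$.
\begin{itemize}
\item $E_1$: forms supported in $U$, with zero average over the circles.
\item $E_2$: circle invariant forms supported in $U\setminus U_I$.
\item $E_3$: circle invariant forms supported in $U_I$.
\item $E_4$: forms supported in $\{r\leq R_2\epsilon\}$.
\end{itemize}
By restriction and averaging, every 3-form is a sum of elements of these spaces, with uniformly bounded norms.

\begin{lem}\label{steps}
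Each $\psi\in E_j$ can be written linearly as
\[
\psi=T\mathsf s+\sum_{i>j}\psi_i+\psi_{\rm err},\qquad\mathsf s\in\mathcal S_0,\quad\psi_i\in E_i,
\]
with $\norm{\mathsf s}+\sum\norm{\psi_i}_0\lesssim\Lambda_j\norm{\psi}_0$ and $\norm{\psi_{\rm err}}_0\lesssim\Lambda_j'\norm{\psi}_0$, where
\[
\begin{array}{c|cccc}
j&1&2&3&4\\\hline
\Lambda_j&1&1&R_1^C&R_2^C\\
\Lambda_j'&R_1^{-c}&R_1^{-c}&R_1^CR_2^{-c}&R_2^CR_3^{-c}.
\end{array}
\]
The exponents $C,c$ do not depend on $p$ or on the $\delta_i$.
\end{lem}

\begin{proof}
Normalise $\norm{\psi}_0=1$. We use the following observation twice. Let $\eta_i\geq0$ be functions with $\sum\eta_i=1$ on the support of $\psi$. Suppose that on the support of $\eta_i$ we have $\psi=db_i+*_idb_i'$ for a model metric $g_i$ close to $g=g_\phi$. Then the closed forms $\gamma=d\sum\eta_ib_i$ and $\sigma=d\sum\eta_ib_i'$ satisfy
\begin{equation}\label{patch}
|\psi-\gamma-*\sigma|\leq C\sum_i\big(|d\eta_i|(|b_i|+|b_i'|)+\eta_i\,|g-g_i|\,|db_i'|\big).
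\end{equation}

\medskip\noindent\emph{The space $E_1$.}
Cover the six dimensional base of $U$ by balls of radius $R_1^{1/2}\epsilon$ with bounded overlap, and take a partition of unity with $\epsilon|d\eta_i|\leq CR_1^{-1/2}$. The base has bounded geometry at scale $r$, and $|F|\leq Cr^{-2}$. By Proposition \ref{ansatz}, normal coordinates and a radial gauge identify the preimage of each ball with a subset of the flat $S^1\times\R^6$. The identification is circle equivariant, with metric error $O(R_1^{-c})$. Apply Lemma \ref{solveprod} to the restriction of $\psi$ over each ball, use \eqref{patch}, and sum the $p$-th powers.

\medskip\noindent\emph{The space $E_2$.}
Replace $\epsilon\theta$ by $ds$ and apply Lemma \ref{solveY}. Multiply each $b_\zeta$ by a cutoff function which vanishes for $r\leq r_y$ and equals one for $r\geq2r_y$, with $r_y$ as in Proposition \ref{ansatz}(4). The bound on $b_\zeta/r$ shows that $db_\zeta$ remains bounded in $L^p$. Since $H^5_c(Y^\circ)=0$, we can choose a compactly supported $\hat h$, linear in $h_{\sigma_3}$, with $d\hat h=F\wedge h_{\sigma_3}$. Define closed forms on $M^\circ$ by
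\begin{equation}\label{lift}
\begin{split}
\gamma&=d(b_{\gamma_3}-\epsilon\theta\wedge b_{\gamma_2})+h_{\gamma_3},\\
\sigma&=d(b_{\sigma_4}-\epsilon\theta\wedge b_{\sigma_3})+h_{\sigma_4}+\epsilon(\theta\wedge h_{\sigma_3}-\hat h).
\end{split}
\end{equation}
Where the cutoffs equal one, these differ from the model solution only by $\epsilon\hat h$ and by the terms $\epsilon F\wedge b_\zeta$. The latter satisfy
\begin{equation}\label{Fterm}
|\epsilon F\wedge b_\zeta|\leq C\,\frac\epsilon r\,\frac{|b_\zeta|}r.
\end{equation}
Transfer $w$ to $M^\circ$ and project it onto $\Lambda^3_1\oplus\Lambda^3_7$ for $\phi$, which changes it by a relative error $O(\epsilon)$. We include the resulting finite dimensional space in $\mathcal W$.

The triple $(\gamma,\sigma,w)$ has norm $\lesssim1$. On $U\setminus U_I$, the residual $\psi-\gamma-*\sigma-w$ has norm $\lesssim R_1^{-c}$, by \eqref{Fterm} and Proposition \ref{ansatz}(4). Its restriction to $U_I$ is supported in $\{r\geq\lambda\}$, where $\phi$ is circle invariant, so it belongs to $E_3$. Its restriction to the complement of $U$ belongs to $E_4$.

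\medskip\noindent\emph{The space $E_3$.}
Rescale by $\lambda^{-1}$ and apply Lemma \ref{solveQ} with $\varrho=\epsilon/\lambda$, $R=R_1$ and $R'=R_2$. Returning to the original scale, cut off each $K\zeta$ on the inside between $r_0\epsilon$ and $2r_0\epsilon$. Cut off all the primitives, including $b_0$, on the outside between $R_2\lambda$ and $2R_2\lambda$. Use these primitives in \eqref{lift}, with no $h$ terms. The only term which survives for $r\leq r_0\epsilon$ is $db_0$. It is pulled back from $S$, so it extends over $S\times A$.

The resulting closed forms have norm $\lesssim R_1^C$. The residual on $\{r\leq R_2\epsilon\}$ belongs to $E_4$. Elsewhere it comes from the outer cutoff, from \eqref{Fterm}, and from the deviation in Proposition \ref{ansatz}(3). Each of these contributes $\lesssim R_1^CR_2^{-c}$.

\medskip\noindent\emph{The space $E_4$.}
By \eqref{hierarchy}, $2R_3\epsilon\leq\epsilon^{2/3}$. Near a singular point the structure is therefore exactly that of $N_y$ on the region we need. We apply Lemma \ref{solveN} with $R=R_2$ and $R'=R_3$, and include its forms $w$ in $\mathcal W$.

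Near $y\in I$, cover $S$ by balls of radius $R_3\epsilon$ with bounded overlap. Multiply a subordinate partition of unity by a cutoff function which equals one for $r\leq R_3\epsilon$ and vanishes for $r\geq2R_3\epsilon$. This gives functions $\eta_i$ with $\epsilon|d\eta_i|\leq C/R_3$. On their supports the metric agrees with that of $A\times\R^3$ up to $O(\epsilon^c)$, by Proposition \ref{ansatz}(2). Apply Lemma \ref{solveprod} with $R=R_2$ to the restriction of $\psi$ over each ball, and use \eqref{patch}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
Let $T_j$ be the sum map on $\mathcal S_0\oplus E_j\oplus\dots\oplus E_4$, acting by $T$ on the first factor. Then $T_1$ has a uniformly bounded right inverse, and $T_5=T$.

Suppose that $T_j$ has a right inverse of norm $\lesssim\Lambda_1\cdots\Lambda_{j-1}$. Apply Lemma \ref{steps} to its $E_j$ component. This gives an approximate right inverse of $T_{j+1}$, with norm $\lesssim\Lambda_1\cdots\Lambda_j$ and error $\lesssim\Lambda_1\cdots\Lambda_{j-1}\Lambda_j'$. By \eqref{hierarchy} the error tends to zero with $\epsilon$. A Neumann series then gives an exact right inverse of $T_{j+1}$, with at most twice the norm.

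After four steps we obtain a right inverse of $T$ with norm $\lesssim R_1^CR_2^C$. By \eqref{hierarchy} this is at most $\epsilon^{-\kappa/2}$ for small $\epsilon$, and the proposition follows.
\end{proof}

\section{Collapsed $G_2$ conifolds}

\subsection{Perturbation to a torsion-free structure}

The following is a variant of \cite[Proposition 10.3.4]{Joyce}.

\begin{lem}\label{bianchi}
Let $\tilde\phi,\tilde\chi$ be smooth closed forms on $M^\circ$. Suppose that $\tilde\phi$ is uniformly close to $\phi$, and that the first derivatives of both forms are bounded by a multiple of $1/r$. Suppose that $\sup|\tilde\chi-\Theta(\tilde\phi)|$ is less than a universal constant, and that $\tilde\chi$ has no component of type $27$ with respect to $\tilde\phi$. Then $\tilde\phi$ is torsion-free.
\end{lem}

\begin{proof}
All types and norms refer to $\tilde\phi$. Write $\tilde\chi=f\Theta+u\wedge\tilde\phi$, where $\Theta=\Theta(\tilde\phi)$, $u$ is a 1-form, and $f$ is close to $1$. Since $\tilde\phi$ is closed, $d\Theta$ has type $14$. So $d\tilde\chi=0$ splits into
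\begin{equation}\label{split}
\pi_7(du)\wedge\tilde\phi=-df\wedge\Theta,\qquad\pi_{14}(du)\wedge\tilde\phi=-f\,d\Theta.
\end{equation}
In particular $|df|\leq C|\pi_7du|$.

In the integrations by parts below, the boundary terms at the singular points are $O(r^5)$ and disappear. First, $\int du\wedge du\wedge\tilde\phi=0$ gives $\norm{\pi_{14}du}_{L^2}^2=2\norm{\pi_7du}_{L^2}^2$. Next, \eqref{split} and $d\tilde\chi=0$ give
\begin{align*}
2\norm{\pi_7du}_{L^2}^2=\Big|\int du\wedge df\wedge\Theta\Big|
&=\Big|\int du\wedge df\wedge(\Theta-\tilde\chi)\Big|\\
&\leq C\sup|\Theta-\tilde\chi|\,\norm{\pi_7du}_{L^2}^2.
\end{align*}
Hence $du=0$, and \eqref{split} gives $d\Theta=0$.
\end{proof}

\begin{thm}\label{perturb}
Under the hypotheses of Theorem \ref{gluing}, for small $\epsilon$ there is a smooth torsion-free $G_2$-structure $\tilde\phi_\epsilon$ on $M^\circ$ with $|\tilde\phi_\epsilon-\phi|\leq C\epsilon^{c_0/2}$. Near each singular point,
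\[
\tilde\phi_\epsilon=(1+a_y)\phi+O((r/\epsilon)^\nu)
\]
for a small constant $a_y$.
\end{thm}

\begin{proof}
Apply Proposition \ref{linear} with $\kappa=c_0/4$, taking $p$ so large that $6/p<c_0/4$. The form $\chi-\Theta(\phi)$ vanishes near the singular points, and $M$ has volume comparable to $\epsilon$. Thus
\[
\norm{\chi-\Theta(\phi)}_1\leq C\epsilon^{3c_0/4}.
\]
Define $\mathcal N$ by
\[
\pi_{27}*\pi_{27}^{\phi+\gamma}(\chi+\sigma)=\pi_{27}(\gamma+*\sigma)+\mathcal N(\gamma,\sigma),
\]
where the unmarked operators refer to $\phi$. For small $\gamma$, the left side vanishes exactly when $\chi+\sigma$ has no component of type $27$ for $\phi+\gamma$.

The map $\mathcal N$ is a smooth pointwise function of $\gamma$, $\sigma$ and $\chi-\Theta(\phi)$. We may replace $\chi+\sigma$ by $\chi+\sigma-\Theta(\phi+\gamma)$ on the left side. The formula for the derivative of $\Theta$ then shows that the derivative of $\mathcal N$ in $(\gamma,\sigma)$ vanishes when all three arguments do. Moreover $\mathcal N(a\phi,-a*\phi)=0$ near the singular points, so $\mathcal N$ respects the weight. For small $\mathsf s,\mathsf s'\in\mathcal S_1$, the algebra property gives
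\begin{gather*}
\norm{\mathcal N(0)}_1\leq C\epsilon^{3c_0/4},\\
\norm{\mathcal N(\mathsf s)-\mathcal N(\mathsf s')}_1\leq C(\norm{\mathsf s}+\norm{\mathsf s'}+\epsilon^{3c_0/4})\norm{\mathsf s-\mathsf s'}.
\end{gather*}
So $\psi\mapsto-\mathcal N(\mathcal R\psi)$ maps a ball of radius $C\epsilon^{3c_0/4}$ in the sections of $\Lambda^3_{27}$ to itself, with Lipschitz constant $O(\epsilon^{c_0/4})$. Let $\psi$ be its fixed point, and put $(\gamma,\sigma,w)=\mathcal R\psi$. This triple has norm $O(\epsilon^{c_0/2})$ and satisfies
\begin{equation}\label{system}
d\gamma=0,\qquad d\sigma=0,\qquad\gamma+*\sigma=-w-\mathcal N(\gamma,\sigma).
\end{equation}

Applying $d^*$ and $d$ to the last equation expresses $(d+d^*)\gamma$ and $(d+d^*)\sigma$ in terms of first derivatives of $w+\mathcal N(\gamma,\sigma)$. Here $w$ is smooth, and $\mathcal N$ has small derivative in $(\gamma,\sigma)$. The system is therefore elliptic, and its $W^{1,p}$ solution is smooth. Near a singular point $w=0$ and $a=a_y$ is constant. There $(\gamma',\sigma')$ satisfies an elliptic system of the same kind, of which zero is a solution. Interior estimates at scale $r$ extend the bound $O((r/\epsilon)^\nu)$ to all scaled derivatives.

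Finally, applying $\pi_{27}$ to \eqref{system} shows that $\tilde\phi_\epsilon=\phi+\gamma$ and $\tilde\chi=\chi+\sigma$ satisfy the hypotheses of Lemma \ref{bianchi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gluing}]
By Theorem \ref{perturb} and \eqref{FHN}, at each singular point $\tilde\phi_\epsilon$ is asymptotic with rate $\nu$ to a constant multiple of $\phi_0$ on the appropriate quotient of $N_0$. A dilation removes the constant. Thus $M$ is a compact $G_2$ conifold with the stated links.

The cone $N_0$ is real analytic with holonomy $G_2$. So its curvature and finitely many covariant derivatives at a point span a 14-dimensional space of endomorphisms. The same holds for $\tilde\phi_\epsilon$ at points close enough to a singularity. Its holonomy group is therefore all of $G_2$.

Away from the nodes, the metrics approach circle bundles over $(Y^\circ,\omega)/\iota$ with fibres of length $2\pi\epsilon$. For small $r_1$, each component of $\{r\leq r_1\}$ has diameter $O(r_1+\epsilon^{1/3})$. This gives the Gromov-Hausdorff convergence.
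\end{proof}

\subsection{Examples}

The condition \eqref{balance} is easy to check when $b_2(Y^\circ)=2$. Suppose that
\begin{equation}\label{criterion}
e(P)\cdot[\omega]^2=0,\qquad e(P)^2\cdot[\omega]<0,\qquad k_{y_0}=4\ \text{ at a real node }y_0.
\end{equation}
Replacing $P$ by its inverse if necessary, we have $e(P)\cdot S^2_{y_0}=-4$. Take $I=\{y_0\}$. The classes $[\omega]$ and $e(P)$ span $H^2(Y^\circ;\R)$. For $a=[\omega]$ both sides of \eqref{balance} vanish, and for $a=e(P)$ the equation determines a positive $v_{y_0}$.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{A double octic.}
Let $q(t)$ be a symmetric $3\times3$ matrix of real quadratic forms in $t=(t_0,\dots,t_3)$, which is positive definite for all real $t\neq0$. Let $l(t)$ be a vector of three real quadratic forms with eight simple common zeros in $\PP^3$, exactly two of them real. These are open conditions. They are satisfied by $q=(\sum t_i^2)\,\mathrm{Id}$ and
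\[
l=\big(t_1(t_1-2t_0),\ t_2(t_2-2t_0),\ t_1^2+t_2^2+t_3^2-t_0^2\big).
\]
So we may take $q$ and $l$ to be general. Then
\[
\hat Y=\{(x,t)\in\PP^2\times\PP^3:\ x^Tq(t)x=0,\ l(t)\cdot x=0\}
\]
is a smooth Calabi-Yau 3-fold without real points. Its projection to $\PP^3$ factors through the double octic
\[
Y=\{u^2=-l^T\operatorname{adj}(q)\,l\}.
\]
We polarise $Y$ by the hyperplane class $H$ of $\PP^3$. It is smoothed by deforming the octic.

At a zero of $l$, the components of $l$ are local coordinates and $q$ is invertible. So $Y$ has a node there, whose preimage in $\hat Y$ is a conic. Where $l\neq0$, the octic is, up to a unit, the discriminant of the binary quadratic form obtained by restricting $q$ to the line $l\cdot x=0$. By Bertini's theorem the three coefficients of this form vanish simultaneously and transversally at finitely many points. These are nodes whose preimages are lines. Elsewhere $\hat Y\to Y$ is an isomorphism.

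Let $D$ be the hyperplane class of $\PP^2$. On $\hat Y$,
\[
D^3=0,\qquad D^2H=4,\qquad DH^2=6,\qquad H^3=2.
\]
The Euler characteristic of $\hat Y$ is
\[
\tfrac13\big(3D^3+4H^3-(2D+2H)^3-(D+2H)^3\big)=-120,
\]
and that of a smooth double octic is $-296$. Each node contributes $2$ to the difference, so there are $88$ nodes: $8$ with conics and $80$ with lines. No line is real, because $\hat Y$ has no real points. Thus $Y$ has two real nodes, three conjugate pairs of nodes with conics, and forty conjugate pairs with lines. Conjugation acts freely on $Y^\circ$.

By the Lefschetz theorem, $\hat Y$ is simply connected and $H^2(\hat Y)$ is spanned by $D$ and $H$. Removing curves changes neither fact, so both hold for $Y^\circ$. Let $P_1$ be the circle bundle of the real line bundle with class $\pm(D-3H)$, and let $P=P_1/\{\pm1\}$. Then
\[
e(P)\cdot H^2=0,\qquad e(P)^2\cdot H=-56.
\]
The 2-sphere in the link of a node is homologous, up to sign, to the exceptional curve. So $k_y=4$ at the conics and $k_y=2$ at the lines. Hence \eqref{criterion} holds, and Theorem \ref{gluing} gives a compact $G_2$ conifold $M$ with $40+3+1$ singular points.

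We now pass to a double cover. The $\Z_2^2$-cover $P_1\to P/\iota$ has three intermediate double covers, namely $P$, $P_1/\iota$ and $P_1/(-\iota)$. The end of $S\times A$ has quaternion fundamental group of order eight, and these three covers restrict to its three connected double covers. One of them therefore extends to the universal cover of $S\times A$. It is not $P$, because the universal cover of $A$ is again asymptotic to a circle fibration over $\R^3/\pm1$ \cite{AH}. We obtain a double cover of $M^\circ$ whose ends are those of $P_1/(\pm\iota)$. Its completion has $40$ singular points with link $S^3\times S^3$, three with link $(S^3\times S^3)/\Z_2$, and one whose link is a quotient by a group of order four. Its holonomy is still $G_2$.

\medskip\noindent\emph{A quadric and a quartic.}
Let $Y\subset\PP^5$ be the intersection of $\{x_0^2+x_1^2+x_2^2+x_3^2=0\}$ with a general real quartic having exactly two real zeros on the line $x_0=\dots=x_3=0$. Then $Y$ is smoothable and has four nodes, all on this line. Its only real points are the two real nodes.

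The smooth locus of the quadric is a vector bundle over $\PP^1\times\PP^1$. By the Lefschetz theorem for quasi-projective varieties \cite{GM}, the map $Y^\circ\to\PP^1\times\PP^1$ is an isomorphism on $H^1$ and $H^2$. Conjugation acts antipodally on each factor, so it lifts to $\mathcal O(2,-2)=T\PP^1\boxtimes T^*\PP^1$. Let $P$ be the circle bundle of the pullback. The two rulings give pencils of quartic K3 surfaces, with classes $D_1,D_2$ such that $H=D_1+D_2$, $D_i^2H=0$ and $D_1D_2H=4$. Hence
\[
e(P)\cdot H^2=0,\qquad e(P)^2\cdot H=-32.
\]
On each link $D_1=-D_2$ is a generator, so $k_y=4$ at every node. Again \eqref{criterion} holds. The resulting conifold has one singular point from the remaining real node, and one from the conjugate pair.
\end{proof}

\subsection{Open directions}

Our construction produces only the cone over $S^3\times S^3$ and its quotients. The cone over $\C\PP^3$, which is the one expected in \cite{JK} and is related to chiral matter in M-theory \cite{AW}, would need a different non-compact model. The linear theory used little about $N$: the shape of its infinite end, the vanishing of $H^4$ of the link, and Lemma \ref{cone7}. This suggests that the main difficulty for other cones is the existence of the model.

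It would also be interesting to know which of these conifolds lie on the boundary of a moduli space of smooth $G_2$ manifolds. The cone over $S^3\times S^3$ has three Bryant-Salamon desingularisations. An example in which all singular points can be resolved in more than one way, by the method of \cite{Kar}, would realise the $G_2$ flop of \cite{AW} on a compact manifold.

\end{document}
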